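\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}
\begin{document}

\title{\textbf{The limit shape of solid and higher-dimensional partitions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that random $d$-dimensional partitions have a limit shape for every $d$. Its trace on a coordinate hyperplane is the limit shape of dimension $d-1$, dilated by $d/(d-1)$. Under the measure $q^{\mathrm{volume}}$ the support of the partition converges to this trace, which for solid partitions is given by an explicit formula. For large $d$ the limit shape has a flat face, unlike the shapes of ordinary and plane partitions.
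\end{abstract}

\section{The statement of the main results}

Let $\N=\{0,1,2,\dots\}$ and $D=d+1$. A $d$-\emph{dimensional partition} of $n$ is a set $\pi\subset\N^{D}$ of $n$ cells which is a down-set for the coordinatewise order. The cases $d=1,2,3$ are those of Young diagrams, plane partitions and solid partitions. We write $p_d(n)$ for their number, and $[\pi]\subset\R_+^D$ for the union of the cubes $x+[0,1)^D$, $x\in\pi$. The \emph{layers} of $\pi$ are
\[
\lambda_k=\{y\in\N^d:(y,k)\in\pi\},\qquad k\ge0 .
\]
We call $\lambda_0$ the \emph{shadow}. If $\pi$ is viewed as a monotone array of integers on $\N^d$, the shadow is its support.

\vskip.2cm
We use two probability measures: the uniform one on the partitions of $n$, and
\[
\PP_\eps(\pi)=e^{-\eps|\pi|}/Z_d(\eps),\qquad Z_d(\eps)=\sum_n p_d(n)e^{-\eps n}.
\]
For example, when $d=1$ and $\eps\to0$, the set $\eps[\pi]$ approaches
\[
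W_1=\{x\in\R_+^2:\ e^{-x_1}+e^{-x_2}>1\},
\]
see \cite{V}. When $d=2$, the theorem of Cerf and Kenyon \cite{CK} (see also \cite{OR}) says that the limit shape, normalized to have volume $2\zeta(3)$, is
\begin{equation}\label{W2}
W_2=\Big\{x\in\R_+^3:\ \int_{[0,2\pi]^3}\log\Big|\sum_{k=1}^3e^{-x_k/2+i\theta_k}\Big|\,d\theta>0\Big\}.
\end{equation}
Both cases are exactly solvable. The following theorems concern all $d$.

\begin{theorem}\label{shape}
For every $d\ge2$ there is a relatively open down-set $W_d\subset\R_+^D$, with convex complement and with volume $dc_d\in(0,\infty)$, which has the following properties. Put $L=(n/dc_d)^{1/D}$. For every $\delta>0$ there is $\eta>0$ such that, for large $n$, a uniform partition $\pi$ of $n$ satisfies
\[
\PP\big(\vol(L^{-1}[\pi]\,\triangle\, W_d)>\delta\big)\le e^{-\eta L^d}.
\]
Under $\PP_\eps$ we have $\vol(\eps[\pi]\,\triangle\,W_d)\to0$ in probability as $\eps\to0$. Moreover,
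\begin{equation}\label{growth}
\log p_d(n)\sim Dc_d\,(n/dc_d)^{d/D}.
\end{equation}
\end{theorem}

\begin{theorem}\label{shadow}
For every $d\ge2$,
\[
\{y\in\R_+^d:\ (y,0)\in W_d\}=\frac{d}{d-1}\,W_{d-1}.
\]
Under $\PP_\eps$ the volume of the symmetric difference between this set and $\eps[\lambda_0]$ tends to $0$ in probability. In particular, the support of a random solid partition converges to the explicit body $\frac32W_2$, and the number of its nonzero parts is $\big(\frac{27}{4}\zeta(3)+o(1)\big)\eps^{-3}$.
\end{theorem}

\begin{theorem}\label{face}
There is $d_0$ such that for $d\ge d_0$ the boundary of $W_d$ has a flat face: it contains a nonempty open piece of a hyperplane $x_1+\dots+x_D=\mathrm{const}>0$.
\end{theorem}

\noindent By contrast, the part of $\partial W_d$ inside the open orthant is analytic and strictly convex for $d=1,2$.

\vskip.2cm
Our starting point is \cite{KKOPSS}. There the generating function of monotone functions on a poset $X$ is written as $\Pi_X(t)\prod_{k\le|X|}(1-t^k)^{-1}$, where the pedestal polynomial $\Pi_X$ is the main eigenvalue of the pedestal matrix; see also \cite{OS}. If $X$ is a growing $d$-dimensional cube and $t=e^{-\eps}$, this function tends to $Z_d(\eps)$. The authors point out that the cancellations behind the formulas of MacMahon and Stanley fail for three-dimensional diagrams. We show which consequences of those formulas survive, and one which does not.

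\vskip.2cm
The order of growth of $\log p_d(n)$ was found in \cite{BPA}. Bounds on the constant are in \cite{Y}, and numerical estimates for $d=3$ are in \cite{DG}. The description of limit shapes of partitions by a Wulff construction is due to Shlosman \cite{Sh} and to Cerf and Kenyon \cite{CK}. For monotone surfaces of any dimension over a bounded domain, Lammers \cite{La} proved a variational principle, extending \cite{CKP}. Section 2 contains the version of it that we need, with a proof. Theorem \ref{shape} requires in addition the control of the unbounded arms of the partition.

\vskip.2cm
The relation between the shape of a facet and the free energy of a step, which lies behind Theorem \ref{shadow}, is classical in the theory of crystals \cite{MS}. Flatness was observed numerically for boxed solid partitions in \cite{WMDB}. Our proof of Theorem \ref{face} adapts the contour method of Galvin and Kahn \cite{GK}, which builds on \cite{Sa} and was developed in \cite{P,FS}. Those arguments on $\Z^d$ rely on its $4$-cycles. The graph arising here has girth six, and we approximate contours by a different, sampling argument.

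\vskip.2cm
Section 2 introduces the surface tension, and Section 3 proves the theorems. Two counting lemmas and some examples are placed in the Appendices.

\section{The surface tension}

\subsection{Heights}

Write $\one=(1,\dots,1)$, and let $|\cdot|$ be the maximum norm on vectors. Every $x\in\R^D$ has the form $(u,0)+t\one$, where $t=x_D$ and
\[
u=u(x)=(x_1-x_D,\dots,x_d-x_D).
\]
This change of variables preserves volume. The \emph{height} of a nonempty proper down-set of $\Z^D$ or $\R^D$ is the function whose value at $u$ is the infimum of the $t$ for which $(u,0)+t\one$ lies outside the set. Put
\[
g(w)=\max(0,-w_1,\dots,-w_d).
\]
We call a function $h$ on a subset of $\R^d$ \emph{admissible} if $h(v)-h(u)\le g(v-u)$ for all $u,v$. The heights of down-sets of $\Z^D$ are exactly the admissible functions $\Z^d\to\Z$. We always add to a partition the complement of the orthant. Its height then satisfies $h\ge g$ and $\sum(h-g)=|\pi|$.

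\vskip.2cm
Admissibility is preserved by $\max$ and $\min$ and, on $\Z^d$, by taking integer parts. An admissible function extends from any subset by the formula $\min_u(h(u)+g(\cdot-u))$, with an infimum if necessary. Along each of the directions $e_1,\dots,e_d,\one$, the increments of an integer admissible function are $0$ or $-1$.

\vskip.2cm
Let $\Delta=\{p\in\R_+^D:\sum p_i=1\}$. The half-space $p\cdot x<0$ has height
\[
\ell_p(u)=-p_1u_1-\dots-p_du_d .
\]
We identify $p$ with the gradient of $\ell_p$ and call it a \emph{slope}. The gradient of an admissible function on $\R^d$ lies in $\Delta$ almost everywhere, and
\begin{equation}\label{slack}
g(w)-\ell_p(w)\ge|w|\min_ip_i .
\end{equation}
The center of $\Delta$ is denoted by $o$.

\subsection{Local counts}

Let $N(R,p,\delta)$ be the number of integer admissible functions on $\{0,\dots,R-1\}^d$ with $|h-\ell_p|\le\delta R$. The \emph{surface tension} is
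\[
\sigma(p)=\sigma_d(p)=\inf_{\delta>0}\ \limsup_{R\to\infty}R^{-d}\log N(R,p,\delta).
\]
It is upper semicontinuous, and $0\le\sigma\le\log2$. It vanishes on $\partial\Delta$. Indeed, for such a slope there is a direction among $e_1,\dots,e_d,\one$ in which all but $2\delta R$ increments on each line take a prescribed value. Also $\sigma(o)\ge(\log2)/D$, since any set of cells with $\sum x_i=0$ can be added to $\{\sum x_i<0\}$.

\vskip.2cm
Let $\varphi$ be admissible on $\R^d$, and let $U$ be a convex polytope. Put $\varphi_L(u)=\lfloor L\varphi(u/L)\rfloor$. Let $N_L(\varphi,U,m)$ be the number of integer admissible functions on $LU\cap\Z^d$ with $|h-\varphi_L|\le m$, and let $\Ent_U(\varphi)=\int_U\sigma(\nabla\varphi)$.

\begin{lemma}\label{local}
The function $\sigma$ is concave and continuous. For each $\theta>0$ the following hold, in each case for all large $L$.
\begin{enumerate}
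\item[(a)] For some $\delta>0$, $\ \log N_L(\varphi,U,\delta L)\le L^d(\Ent_U(\varphi)+\theta)$.
\item[(b)] If $\varphi$ is piecewise affine with slopes in the interior of $\Delta$, then for some $m$ independent of $L$, $\ \log N_L(\varphi,U,m)\ge L^d(\Ent_U(\varphi)-\theta)$.
\item[(c)] For every $\delta>0$, $\ \log N_L(\varphi,U,\delta L)\ge L^d(\Ent_U(\varphi)-\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $\kappa>0$. Almost every $x\in U$ is a point of differentiability of $\varphi$ and a Lebesgue point of $\sigma(\nabla\varphi)$. For such $x$ choose $\delta_x$ which attains the infimum defining $\sigma(\nabla\varphi(x))$ up to $\kappa$. On a small cube of side $\rho$ centered at $x$, the function $\varphi$ is within $\delta_x\rho/4$ of its tangent plane, and the mean of $\sigma(\nabla\varphi)$ is within $\kappa$ of its value at $x$. By Vitali's theorem, finitely many disjoint such cubes cover $U$ up to measure $\kappa$.

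For small $\delta$, the restriction of $h$ to a dilated cube is, up to a translation, one of the functions counted by $N(\lfloor\rho L\rfloor,\nabla\varphi(x),\delta_x)$. To determine the rest of $h$, record one value on each line parallel to $e_1$, and the increments at the uncovered sites. This gives a further factor $e^{O(\kappa L^d)}$.

\vskip.2cm
(b) Let $\gamma$ be the least coordinate of the slopes of $\varphi$, and let $\kappa<\gamma/4$. For a piece with slope $p$ choose a large $R$ with $\log N(R,p,\kappa^2)\ge R^d(\sigma(p)-\kappa)$. Pack the dilated piece with cubes of side $R$, leaving gaps $\kappa R$ between them. Keep them at distance at least $m$ from its boundary, where $m$ is the largest of the numbers $R$. The cubes cover a fraction $1-O(\kappa)$ of $LU$.

On each cube choose independently a translate of a function counted by $N(R,p,\kappa^2)$, placed within $\kappa^2R+1$ of $L\varphi(\cdot/L)$. By \eqref{slack} and the inequality $2\kappa^2R+2\le\gamma\kappa R$, these choices together form an admissible function. Extend it, and truncate the extension between $\varphi_L-m$ and $\varphi_L+m$. This proves (b).

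\vskip.2cm
Let $p=tp'+(1-t)p''$ with $p',p''$ interior. Then $\ell_p$ is a uniform limit of functions which have slopes $p'$ and $p''$ on alternating thin slabs, in proportions $t$ and $1-t$. So (b) gives concavity in the interior of $\Delta$. Continuity at $\partial\Delta$ follows from semicontinuity, since $\sigma\ge0$ vanishes there.

\vskip.2cm
(c) Interpolate $\varphi$ linearly on the simplices with vertices
\[
a,\quad a+\rho e_{i_1},\quad a+\rho(e_{i_1}+e_{i_2}),\quad\dots,\quad a+\rho\one\qquad(a\in\rho\Z^d).
\]
The interpolant $\psi$ is admissible, and $(1-\rho)\psi+\rho\ell_o$ has interior slopes. As $\rho\to0$ along a sequence, this function tends to $\varphi$ uniformly on $U$, and its gradient converges almost everywhere. Apply (b) and the continuity of $\sigma$.
\end{proof}

\section{Proofs of the main results}

The argument has three steps.

\begin{enumerate}
\item We reduce the counting of partitions to a variational problem, whose unique solution is the Legendre transform of $\sigma$.
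\item We bound the shadow from inside by stacking well separated layers. Deleting the bottom layer gives a matching bound on its volume.
\item For large $d$ we show that each step on a surface of slope $o$ costs entropy proportional to its area. This makes $\sigma$ conical at $o$, which produces the face.
\end{enumerate}

\subsection{The limit shape}

Let $d\ge2$. The \emph{tails} of $\pi$ at distance $m$ are the $D$ sets $\pi\cap\{x_i\ge m\}$. The following estimate is proved in Section \ref{apptail}.

\begin{lemma}\label{tail}
Let $T\ge1$ and $m\ge Tn^{1/D}$. The partitions of size at most $n$ have at most $\exp(CT^{-1/4}n^{d/D})$ different tails at distance $m$, where $C=C(d)$.
\end{lemma}

A partition is determined by these tails and by its height on $\{|u|\le m\}$. Taking $T=1$, we recover the bound $\log p_d(n)\le Cn^{d/D}$ of \cite{BPA}.

\vskip.2cm
Let $\mathcal Y$ be the set of admissible $\varphi\ge g$ on $\R^d$ for which $\vol(\varphi)=\int(\varphi-g)$ is finite. These are the heights of the down-sets of $\R_+^D$ of finite volume. The volume of a symmetric difference is the $L^1$ distance between the heights. Put $\Ent(\varphi)=\int_{\R^d}\sigma(\nabla\varphi)$.

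\begin{claim}\label{lower}
Let $\varphi\in\mathcal Y$, let $U$ be a cube, and let $\theta>0$. If $L$ is large and $n\ge L^D(\vol(\varphi)+\theta)$, then $\log p_d(n)\ge L^d(\Ent_U(\varphi)-\theta)$. Consequently $\Ent(\varphi)\le C\vol(\varphi)^{d/D}$.
\end{claim}

\begin{proof}
Take a function counted by $N_L(\varphi,U,\delta L)$ and add $\lceil\delta L\rceil$ to it. The result $h$ satisfies $h\ge g$. Consider the smallest partition with height $h$ on $LU$. It lies in a cube of side $O(L)$, and its height is everywhere at most $\varphi_L+2\delta L+1$. So its size is at most $L^D(\vol(\varphi)+O(\delta)+o(1))$. Different functions give different partitions. Now use Lemma \ref{local}(c) and the monotonicity of $p_d$.
\end{proof}

We define
\begin{equation}\label{wulff}
W_d=\{x\in\R_+^D:\ p\cdot x<d\,\sigma(p)\text{ for some }p\in\Delta\}.
\end{equation}
This is a nonempty, relatively open down-set with convex complement. Its height is the convex function
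\[
\omega(u)=\max_{p\in\Delta}\big(d\,\sigma(p)+\ell_p(u)\big).
\]
For $d=1$ we have $\sigma(p)=-p_1\log p_1-p_2\log p_2$, so \eqref{wulff} gives the set $W_1$ of Section 1.

\begin{lemma}\label{calib}
The volume $dc_d$ of $W_d$ is finite. Every $\varphi\in\mathcal Y$ satisfies $\Ent(\varphi)\le c_d+\vol(\varphi)$, with equality if and only if $\varphi=\omega$.
\end{lemma}

\begin{proof}
By the definition of $\omega$, and since $g=u\cdot\nabla g$, we have almost everywhere
\begin{equation}\label{point}
d\,\sigma(\nabla\varphi)\le\omega-u\cdot\nabla\varphi=(\omega-g)-u\cdot\nabla(\varphi-g).
\end{equation}
At a point where $\omega$ is differentiable, equality holds exactly when $\nabla\varphi=\nabla\omega$. For a nonnegative integrable Lipschitz function $\psi$,
\[
-\int_{|u|\le T}u\cdot\nabla\psi=d\int_{|u|\le T}\psi-T\int_{|u|=T}\psi,
\]
and the last term tends to zero along some sequence $T\to\infty$.

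Since $\sigma$ is continuous and vanishes on $\partial\Delta$, \eqref{slack} shows that $\omega-g\to0$ at infinity. So for $t>0$ the function $\varphi^t=\max(\omega-t,g)$ equals $g$ outside a compact set. Where $\varphi^t>g$, we have equality in \eqref{point} and $\omega-g\ge\varphi^t-g$. Integrating and using Claim \ref{lower}, we get
\[
D\vol(\varphi^t)\le d\Ent(\varphi^t)\le C\vol(\varphi^t)^{d/D}.
\]
Letting $t\to0$ shows that $\vol(\omega)<\infty$.

Integration of \eqref{point} now gives the inequality. Equality means that $\varphi-\omega$ is constant, and an integrable constant is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}]
Let $L=(n/dc_d)^{1/D}$. We have $\Ent(\omega)=Dc_d$. Apply Claim \ref{lower} to $r\omega(\cdot/r)$ and let $r\uparrow1$. This gives $\log p_d(n)\ge(Dc_d-o(1))L^d$.

The set $\mathcal K=\{\varphi\in\mathcal Y:\vol(\varphi)\le dc_d\}$ is compact for locally uniform convergence, since $\varphi(0)^D\le\vol(\varphi)$. Take $\varphi\in\mathcal K$ and $\theta>0$. Use Lemma \ref{tail} for the tails at distance $TL$, with $T$ large, and Lemma \ref{local}(a) on $[-T,T]^d$. We obtain a neighborhood of $\varphi$ which contains the rescaled heights of at most $\exp(L^d(\Ent(\varphi)+\theta))$ partitions of $n$. A finite cover of $\mathcal K$ and Lemma \ref{calib} give \eqref{growth}.

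If $\vol(L^{-1}[\pi]\triangle W_d)>\delta$, the rescaled height of $\pi$ lies in
\[
\Big\{\varphi\in\mathcal K:\ \int(\omega-\varphi)_+\ge\delta/2\Big\},
\]
because the two bodies have equal volumes. This set is compact by dominated convergence, and $\Ent<Dc_d$ at each of its points. A finite cover of it gives the exponential bound.

Finally, $Dc_d(v/dc_d)^{d/D}-v$ has its unique maximum at $v=dc_d$. So \eqref{growth} implies that $\eps^D|\pi|\to dc_d$ in probability under $\PP_\eps$. Given $|\pi|$, the measure $\PP_\eps$ is uniform, and the statement for $\PP_\eps$ follows.
\end{proof}

\subsection{The shadow}

\begin{lemma}\label{step}
Let $p'\in\R^d$ be an interior slope for dimension $d-1$, and let $\theta>0$. For all large integers $m$,
\[
(m+1)\,\sigma_d\Big(\frac{(p',m)}{m+1}\Big)\ge\sigma_{d-1}(p')-\theta .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{local}(b) in dimension $d-1$. It gives $m_0$ and, for large $L$, at least $\exp(L^{d-1}(\sigma_{d-1}(p')-\theta))$ integer admissible functions on $[0,L]^{d-1}\cap\Z^{d-1}$ within $m_0$ of $\lfloor\ell_{p'}\rfloor$. Extend each to $\Z^{d-1}$, keeping this bound.

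For $0\le k<L$ let $h_k$ be any of these functions. For the other $k\in\Z$ let $h_k=\lfloor\ell_{p'}\rfloor$. If $m\ge2m_0$, the down-sets of $\Z^d$ with heights $h_k-mk$ decrease with $k$. They are therefore the layers of a down-set of $\Z^D$. Its height is within a bounded distance of $\ell_p$, where $p=(p',m)/(m+1)$.

Let $U$ be the image of $[0,1]^{d-1}\times[0,1]$ under the map
\[
(w,k)\mapsto(w,0)+\big(\ell_{p'}(w)-(m+1)k\big)\one .
\]
Its volume is $m+1$. Different choices of the $h_k$ give heights which differ within a bounded distance of $LU$. There are at least $\exp(L^d(\sigma_{d-1}(p')-\theta))$ choices. Apply Lemma \ref{local}(a) to polytopes slightly larger than $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shadow}]
Put $r=d/(d-1)$, $Q=rW_{d-1}$ and $Q'=\{y:(y,0)\in W_d\}$. If $y\in Q$, then $p'\cdot y<d\,\sigma_{d-1}(p')$ for some $p'$, which we can take interior. Lemma \ref{step} and \eqref{wulff} give $y\in Q'$. Thus $Q\subset Q'$.

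If $y\in Q'$, then $W_d$ contains a small cube $(y,0)+[0,\delta]^D$. By Theorem \ref{shape}, the down-set $\eps[\pi]$ meets this cube with probability tending to one. Hence
\begin{equation}\label{inside}
\PP_\eps\big(y\in\eps[\lambda_0]\big)\to1\qquad(y\in Q').
\end{equation}

The layers $\lambda_1,\lambda_2,\dots$ again form a $d$-dimensional partition. It follows that $\PP_\eps(\lambda_0=\lambda)\le e^{-\eps|\lambda|}$ for every $\lambda$, and so
\[
\PP_\eps(|\lambda_0|=k)\le p_{d-1}(k)\,e^{-\eps k}.
\]
Write $k=\eps^{-d}\vol(sW_{d-1})$. Use \eqref{growth} in dimension $d-1$; for ordinary partitions this is the Hardy--Ramanujan asymptotics, with $c_1=\zeta(2)$. Uniformly for $s\ge1$, the logarithm of the right side is
\[
c_{d-1}\,\eps^{-(d-1)}s^{d-1}\big(d-(d-1)s+o(1)\big).
\]
The last factor is negative for $s>r$. Summing over $k$, we find that $\eps^d|\lambda_0|\le\vol(Q)+o(1)$ with probability tending to one.

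Together with \eqref{inside}, this gives $\vol(Q')\le\vol(Q)$ and the convergence of the shadow. If some $y$ lay in $Q'\setminus Q$, so would a small cube $y+[0,\delta]^d$. Hence $Q'=Q$. For $d=3$ the volume of $Q$ is $(3/2)^3\cdot2\zeta(3)$.
\end{proof}

\subsection{The flat face}

The \emph{level} of a cell $x\in\Z^D$ is $\sum x_i$, and $V_k$ is the set of cells of level $k$. A \emph{root} is a vector $e_i-e_j$ with $i\ne j$. Let $\Gamma$ be the $D$-regular bipartite graph on $V_0\cup V_1$ with edges $\{x,x+e_j\}$; such an edge has \emph{direction} $j$.

\vskip.2cm
A \emph{contour} is a finite set $M$ of at least two vertices of $\Gamma$ such that $M$ and its complement are connected, and every edge leaving $M$ starts in $V_0$. These edges are the \emph{boundary edges}. We write
\[
A=M\cap V_1,\quad G=M\cap V_0,\quad B=V_1\setminus M,\quad H=V_0\setminus M,\quad t=|G|-|A|.
\]
There are no edges between $A$ and $H$. Every vertex of $G$ has a neighbor in $A$, and every vertex of $B$ has a neighbor in $H$. In particular $H$ determines $M$. Since $A-e_j\subset G$, there are exactly $t$ boundary edges in each direction $j$. They start at the vertices of $G\setminus(A-e_j)$.

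\vskip.2cm
A \emph{sketch} of $M$ is a triple $(S,T,j)$ with $A\subset S\subset V_1$ and $H\subset T\subset V_0$, such that no edge of direction $j$ joins $S$ to $T$. The next lemma is proved in Section \ref{appsketch}.

\begin{lemma}\label{sketch}
Let $d\ge d_0$. For all $t$ and $L\ge1$ there is a family of at most $C(d)L^de^{t/10}$ triples which contains a sketch of every contour with the given $t$ and with $G\subset\{|u|\le L\}$.
\end{lemma}

Let $\Omega_L$ be the set of down-sets $I\subset\Z^D$ which contain no cell of $V_0$ with $|u|>L$ and contain every cell of $V_{-1}$ with $|u|>L+1$. For $|u|>L+D+1$, the height of such a set equals the height $h_0=\lceil\ell_o\rceil$ of $\{\sum x_i<0\}$. We may therefore place arbitrary elements of $\Omega_L$ side by side, using translations from $D\Z^d$. The definition of $\sigma$ then gives
\begin{equation}\label{omega}
\log|\Omega_L|\le\sigma(o)\,(2L+O(1))^d .
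\end{equation}
For a set $X$ of cells, let $\Omega_L(X)=\{I\in\Omega_L:X\subset I\}$.

\begin{lemma}\label{peierls}
Let $d\ge d_0$ and $k\ge1$. Let $X\subset V_k\cup V_{k+1}$ be finite and connected in $\Z^D$. Suppose that $X\cap V_k$ meets at least $t_0\ge1$ lines parallel to some root. Then
\[
|\Omega_L(X)|\le C(d)L^de^{-t_0/6}\max_j|\Omega_L(X-e_j)| .
\]
\end{lemma}

\begin{proof}
Let $I\in\Omega_L(X)$. Call the vertices of $I\cap V_1$ \emph{particles} and those of $V_0\setminus I$ \emph{holes}. No particle is adjacent to a hole.

\vskip.2cm
\emph{The contour.} The cells of $V_1$ below a cell of positive level form a discrete simplex, connected by roots. So the cells of $V_1$ below $X$ lie in one component $M_0$ of the subgraph of $\Gamma$ induced by the particles and their neighbors. Let $M$ be the complement of the infinite component of $\Gamma\setminus M_0$.

An edge leaving $M$ starts at a vertex of $M_0$ which is not a particle. So $M$ is a contour, and
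\begin{equation}\label{bdry}
\begin{array}{l}
\text{no boundary edge contains a particle or a hole, and}\\
\text{its endpoint in }G\text{ is adjacent to a particle of }A.
\end{array}
\end{equation}
Every cell of $V_0$ with $|u|>L$ is joined to infinity by a path of holes and their neighbors, so it lies in $H$.

The set $A$ contains a translate of $X\cap V_k$. On each line parallel to $e_i-e_j$ which meets $A$, take the last point $a$ of $A$. Then $a-e_j$ starts a boundary edge of direction $i$. Hence $t\ge t_0$. Assign to $I$ a sketch $(S,T,j)$ of $M$ from the family of Lemma \ref{sketch}.

\vskip.2cm
\emph{The shift.} Take a cell of $I$ of level at least $1$. By \eqref{bdry}, the cells of $V_1$ below it lie all in $A$ or all in $B$. We call it \emph{inner} or \emph{outer} accordingly. Likewise, a cell of level at most $0$ missing from $I$ is inner or outer according as the cells of $V_0$ above it lie in $G$ or in $H$. Define a set $J$ as follows.
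\begin{itemize}
\item At levels $\ge1$, it consists of the outer cells of $I$ and of the inner cells of $I$ shifted by $-e_j$.
\item At levels $\le-1$, it misses exactly the outer missing cells and the inner missing cells shifted by $-e_j$.
\item On $H$ it agrees with $I$. For $a\in A$, it contains $a-e_j$ if and only if $a\in I$. On the $t$ remaining vertices $G\setminus(A-e_j)$, called \emph{free}, it is arbitrary.
\end{itemize}

We check that $J$ is a down-set. Only covering relations involving level $0$ need attention. Suppose $x\in V_0$ and $x+e_i\in J$. If $x+e_i$ is an outer particle, then $x\in H\cap I$. Otherwise $x+e_i+e_j$ is an inner cell of $I$, so $x+e_j\in A\cap I$. In both cases $x\in J$.

Now suppose $x\in V_{-1}\setminus J$. If $x$ is an outer missing cell, then $x+e_i$ is a hole in $H$. Otherwise $x+e_j$ is a hole in $G$, so $x+e_j+e_i\in A\setminus I$ by \eqref{bdry}. In both cases $x+e_i\notin J$.

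Since $G\subset\{|u|\le L\}$ and $X$ is inner, we get $J\in\Omega_L(X-e_j)$. Moreover, $J$, $M$ and $j$ determine $I$. Indeed, the cells of $V_0$ comparable with an outer cell lie in $H$, while those comparable with a shifted inner cell lie in $G$.

\vskip.2cm
\emph{The count.} Fix $t$ and the sketch $(S,T,j)$. By the definition of a sketch, $(S\setminus A)-e_j$ and $T\cap G$ are disjoint sets of free vertices. Choose $J$ at random, with independent choices at the free vertices. Include a vertex of $(S\setminus A)-e_j$ with probability $1/4$, and any other free vertex with probability $1/2$.

For a given $J$ put $O=\{a\in S:a-e_j\in J\}$. If $I$ can produce $J$, it does so with probability at most
\begin{equation}\label{flow}
(3/4)^t\,(1/3)^{|O\setminus A|}\,(2/3)^{|T\cap G|}.
\end{equation}
The set $K=(O\setminus A)\cup(T\cap G)$ is a vertex cover of the subgraph induced on $O\cup T$. It is a minimal cover. Indeed, a vertex of $O\setminus A$ has a neighbor in $H=T\setminus K$. A vertex of $T\cap G$ is free, so by \eqref{bdry} it is adjacent to a particle of $A$, and this particle lies in $O\setminus K$. Finally, $K$ determines $H$, hence $M$, hence $I$.

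We use an observation from \cite{FS}. Suppose that the vertices of a graph with finitely many edges have nonnegative weights, and that the two weights on each edge sum to one. Then the products of the weights over the minimal vertex covers sum to at most one. To see this, fix an edge. Every minimal cover contains an endpoint $v$ of it, and deleting $v$ leaves a minimal cover of the graph without $v$. The assertion follows by induction on the number of edges.

Thus the sum of \eqref{flow} over all $I$ which can produce $J$ is at most $(3/4)^t$. Summing over $J$, at most $(3/4)^t|\Omega_L(X-e_j)|$ sets $I$ have the given $t$ and the given sketch. Sum over the sketches and over $t\ge t_0$, and note that $\log(4/3)-1/10>1/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{face}]
Let $F=\{u:\omega(u)=d\,\sigma(o)+\ell_o(u)\}$. Over $F$ the boundary of $W_d$ lies in the hyperplane $\sum x_i=dD\sigma(o)$. We must show that $F$ has interior points.

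Regard $\sigma$ as a concave function of the gradient. Then $-F/d$ is its superdifferential at $o$. So $F$ is compact, convex and nonempty, and
\begin{equation}\label{deriv}
\lim_{\delta\downarrow0}\frac{\sigma(o)-\sigma(o+\delta v)}{\delta}=\frac1d\max_{u\in F}u\cdot v .
\end{equation}
Suppose that $F\subset u_0+\nu^\perp$ for some $u_0\in F$ and a unit vector $\nu$. Use orthonormal coordinates $(y_1,y')$ with $y_1$ along $\nu$. For small $\eta>0$ put
\[
\psi=(\eta-|y_1|-\eta|y'|)_+,\qquad\varphi=\ell_o+\delta\psi .
\]
The support of $\psi$ has volume $O(\eta)$ and lies inside $U=[-d,d]^d$. The derivatives of $\psi$ in $y'$ are $O(\eta)$, and $\int u_0\cdot\nabla\psi=0$. So \eqref{deriv} gives
\begin{equation}\label{small}
\lim_{\delta\downarrow0}\frac1\delta\int_U\big(\sigma(o)-\sigma(\nabla\varphi)\big)\le C\eta^2,
\end{equation}
with $C$ independent of $\eta$.

Now fix $\eta$ and a small $\delta$, and let $L\to\infty$. Put $k=\lfloor\delta\eta L\rfloor$ and $P=\{|y_1|\le\eta/4,\ |y'|\le1/4\}$. On $P$ we have $\psi\ge\eta/2$. Choose a connected set $X\subset V_k\cup V_{k+1}$ which contains all cells of these levels with $u(x)\in LP$, and such that $u(X)$ is within a bounded distance of $LP$. The projections of the roots span $\R^d$, so one of them is transversal to $\nu^\perp$. Hence $X\cap V_k$ meets at least $cL^{d-1}$ lines parallel to this root, where $c>0$ does not depend on $\eta$ or $\delta$.

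Consider the functions given by Lemma \ref{local}(b) for $\varphi$ and $U$. By \eqref{slack}, each extends to an admissible function which equals $h_0$ for $|u|>L'$, where $L'=dL+O(1)$. Near $LP$ the corresponding down-set contains all cells of level at most $D\delta\eta L/2-O(1)$, so it contains $X$. Together with \eqref{omega}, this gives
\[
\liminf_{L\to\infty}\ L^{-d}\log\frac{|\Omega_{L'}(X)|}{|\Omega_{L'}|}\ \ge\ -\int_U\big(\sigma(o)-\sigma(\nabla\varphi)\big)-\theta,
\]
where $\theta>0$ can be chosen arbitrarily small in advance.

On the other hand, Lemma \ref{peierls} can be applied $k$ times in succession, to $X$ and its translates. It shows that the upper limit of the same expression is at most $-c\delta\eta/6$. So the limit in \eqref{small} is at least $c\eta/6$. For small $\eta$ this is a contradiction.
\end{proof}

\begin{remark}
The proof does not give a useful value of $d_0$, and we do not know whether $W_3$ has a flat face. We also do not determine $c_d$ for $d\ge3$. The convergence of the shadow is proved here for $\PP_\eps$ only, not for the uniform measure at each $n$.
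\end{remark}

\section{Appendices}

\subsection{Counting tails}\label{apptail}

\begin{proof}[Proof of Lemma \ref{tail}]
By symmetry it suffices to treat the direction $e_D$. We may assume that $m$ is an integer. The layer $\lambda_m$ has $k\le n/m$ cells. It is empty or a connected set containing the origin, so there are at most $e^{Cn/m}$ possibilities for it.

Assign each cell of $\lambda_m$ to the lattice line through it in the direction of one of its largest coordinates. Consider such a line, with fixed coordinates $z\in\N^{d-1}$. It contains more than $|z|$ cells of $\lambda_m$. So in each direction at most $k^{1-1/d}$ of these lines have $|z|\ge k^{1/d}$, and at most $Ck^{1-1/d}$ have $|z|<k^{1/d}$.

Suppose a line contains $a$ cells of $\lambda_m$. The layers $\lambda_{m+1},\dots,\lambda_{2m}$ can meet it in at most $\binom{a+m}{m}\le e^{2\sqrt{am}}$ ways. The numbers $a$ sum to at most $dk$. By the Cauchy--Schwarz inequality, the logarithm of the number of choices for these layers, given $\lambda_m$, is at most
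\[
C\sqrt{m\,k^{2-1/d}}\le C\,n^{1-\frac1{2d}}\,m^{-\frac{d-1}{2d}}\le C\,T^{-1/4}n^{d/D}.
\]
Repeat this with $2m,4m,\dots$ in place of $m$, and sum the geometric series.
\end{proof}

\subsection{Counting sketches}\label{appsketch}

\begin{proof}[Proof of Lemma \ref{sketch}]
In this proof $C$ and $\kappa$ are absolute constants, $D$ is large, and distances are measured in $\Gamma$. We produce a sketch of $M$ by recording information about $M$ in stages, and we count the possible records.

\vskip.2cm
\emph{1. A net on the boundary.} Let $\{v,b\}$ be a boundary edge, with $v\in G$. Choose a neighbor $a\in A$ of $v$ and a neighbor $h\in H$ of $b$. For each root $r=e_j-e_i$, the walk
\[
a-e_i,\quad a+r,\quad v+r,\quad b+r,\quad h+r,\quad h+e_j
\]
goes from $G$ to $B$, so it uses a boundary edge. At each of the five positions, different roots give different edges. Hence at least $D(D-1)/5$ boundary edges lie within distance $4$ of $v$. In all there are $Dt$ boundary edges, so $t\ge(D-1)/5$.

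Choose a maximal set of such vertices $v$ at mutual distances greater than $8$, and call it the net. It has at most $5t/(D-1)$ elements. Every endpoint of a boundary edge is within distance $9$ of it.

Hexagons generate the cycle space of $\Gamma$ over $\Z/2$. Indeed, replacing the steps $+e_i,-e_j,+e_k$ of a closed walk by $+e_k,-e_j,+e_i$ changes it by a hexagon or by nothing. Such replacements allow all steps to be cancelled.

As in \cite{Ti}, it follows that the boundary edges cannot be split into two nonempty classes with no hexagon meeting both. Otherwise each hexagon, and hence each cycle, would meet the first class an even number of times. But $M$ and its complement are connected, so some cycle contains exactly one edge from each class.

Thus the net is connected by steps of length at most $20$. The number of possible nets is at most $C(d)L^d\exp(Ct\log D/D)$. We record the net.

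\vskip.2cm
\emph{2. Away from the boundary.} Let $Y_1$ be the set of vertices within distance $9$ of the net. At most $tD^{10}$ edges leave it. Every component of $\Gamma\setminus Y_1$ lies inside $M$ or outside $M$, and the infinite one lies outside. At most $t/D$ components have more than $D^{11}$ outgoing edges. For each of them we record whether it lies in $M$.

Each remaining finite component has at most $2D^{22}$ vertices. To see this, take a finite set of $z$ vertices, at least half of which lie in $V_0$, say. By the Loomis--Whitney inequality they meet at least $(z/2)^{1/2}$ lines parallel to one of the roots $e_i-e_D$. Each line gives a different outgoing edge.

Add these small components to $Y_1$. We obtain a known set $Y$ with $|Y|\le tD^\kappa$, where $\kappa$ is an integer, such that $M\setminus Y$ is known.

\vskip.2cm
\emph{3. Sampling.} Put $s=2\kappa+1$, and let $\Sigma$ be the set of sums of $s$ roots. Then $|\Sigma|\ge D^s$. For $z\in\Sigma$, one passes from $v$ to $v+z$ in $2s$ steps of prescribed directions, and each direction has $t$ boundary edges. So there are at most $4st$ vertices $v$ for which exactly one of $v$ and $v+z$ lies in $M$. It follows that for all but $16st$ vertices $v$, more than three quarters of the set $v+\Sigma$ lies on the same side of the contour as $v$.

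Let $Z$ be a random subset of $M\cap Y$, containing each vertex independently with probability $\rho=D^{-\kappa-1}$. The number
\[
E(v)=|(v+\Sigma)\cap(M\setminus Y)|+\rho^{-1}|(v+\Sigma)\cap Z|
\]
has mean $|(v+\Sigma)\cap M|$ and variance at most $|\Sigma|/\rho$. It differs from its mean by $|\Sigma|/4$ or more with probability at most $16D^{-\kappa}$. Put
\[
\widetilde M=(M\setminus Y)\cup\{v\in Y:E(v)>|\Sigma|/2\}.
\]
By Markov's inequality there is a choice of $Z$ with $|Z|\le3t/D$ and $|M\triangle\widetilde M|\le Ct$. We record this subset of $Y$, which has at most $\exp(Ct\log D/D)$ possible values. It determines $\widetilde M$.

\vskip.2cm
\emph{4. Lowering the degrees.} We use the following operation, in the manner of \cite{Sa,GK}. Let $R\subset V_0$ be a known set such that $R\cap G$ has at most $Ct$ vertices, all within distance $1$ of $Y$. While some $a\in A$ has more than $\sqrt D$ neighbors in $R$, record $a$ and delete its neighbors from $R$. This happens at most $Ct/\sqrt D$ times, so there are at most $\exp(Ct\log D/\sqrt D)$ possible records. No vertex of $H$ is deleted, and in the end every vertex of $A$ has at most $\sqrt D$ neighbors in $R$. There is a symmetric operation, with $V_0,G,A,H$ replaced by $V_1,B,H,A$.

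First apply the operation to $R=V_0\setminus\widetilde M$. Let $S_1$ be the set of vertices of $V_1$ with at most $\sqrt D$ neighbors in the resulting set. Then $A\subset S_1$. A vertex of $S_1\setminus A$ has at least $D-\sqrt D$ neighbors in $G\cup(H\cap\widetilde M)$, and at most $CDt$ edges join $B$ to that set. So $S_1\setminus A$ has at most $Ct$ vertices, all within distance $1$ of $Y$. Symmetrically, from $V_1\cap\widetilde M$ we obtain a set $T_1\supset H$ with the same bounds for $T_1\setminus H$.

Next apply the operations to $T_1$ and $S_1$, obtaining $T_2\supset H$ and $S_2\supset A$. Let $S_3$ consist of the vertices of $S_2$ with at most $\sqrt D$ neighbors in $T_2$, and define $T_3$ symmetrically. We still have $A\subset S_3$ and $H\subset T_3$. Every edge between $S_3$ and $T_3$ has an endpoint in $S_3\setminus A$ or in $T_3\setminus H$. So there are at most $Ct\sqrt D$ such edges.

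Take the first direction $j$ which contains at most $Ct/\sqrt D$ of them. For each of these edges, record an endpoint outside $A\cup H$ and delete it from $S_3$ or $T_3$. The result is a sketch $(S,T,j)$ of $M$.

\vskip.2cm
The total number of records is at most $C(d)L^d\exp(Ct\log D/\sqrt D)$. For large $D$ this is the required bound.
\end{proof}

\subsection{Examples}

\paragraph{1. Plane partitions.} In \eqref{W2} put $x_3=0$. The inequality becomes $e^{-x_1/2}+e^{-x_2/2}>1$, which defines $2W_1$. So for $d=2$ the first assertion of Theorem \ref{shadow} can be read off from the known formula.

\paragraph{2. Solid partitions.} The rescaled support converges to the body
\[
\Big\{x\in\R_+^3:\ \int_{[0,2\pi]^3}\log\Big|\sum_{k=1}^3e^{-x_k/3+i\theta_k}\Big|\,d\theta>0\Big\}.
\]
By symmetry, the same holds for the projections of $\pi$ along the other three axes. The constant $c_3$ does not appear in this formula. MacMahon's conjectured product would give $c_3=\zeta(4)\approx1.08$, whereas the simulations in \cite{DG} suggest $c_3\approx1.16$.

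\paragraph{3. Coordinate subspaces.} Iterating Theorem \ref{shadow}, the intersection of $W_d$ with a coordinate subspace of dimension $k+1$ is $\frac dkW_k$, for $1\le k\le d$. Thus in every dimension the limit shape meets each coordinate plane in the region
\[
e^{-x_i/d}+e^{-x_j/d}>1 .
\]
For $d\ge d_0$ the same surface has these analytic traces on the coordinate planes and a flat face normal to the main diagonal.

\end{document}
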